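# Webs, Springer fibers, and the semicanonical basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Kuperberg's web basis in the ring of $\mathrm{SL}_3$-invariants of $n$ vectors is Lusztig's dual semicanonical basis, answering a question of Fomin and Pylyavskyy. The proof also shows that webs compute the characteristic cycles of all Schubert varieties in two-step flag varieties.

The ring of invariants of $n$ vectors in three-dimensional space has a basis made of planar graphs, the *webs* of G. Kuperberg [19]. It was once hoped that this is the dual canonical basis, but M. Khovanov and Kuperberg [18] found a counterexample. S. Fomin and P. Pylyavskyy [5], [6, §11] then suggested that it might be the dual *semicanonical* basis of G. Lusztig; see also [2, 24]. That basis is defined by Euler characteristics of varieties of composition series of generic modules over a preprojective algebra, which is in general of wild type. In this paper we prove that the two bases coincide, for every $n$ and in every degree. The main tool is a local study of two components of a Springer fiber that meet in codimension one.

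We begin by recalling the two bases. We then attach invariants to flags stable under a nilpotent operator, express them through vanishing cycles, and describe how the relevant components meet. Our main results come next. We go on to interpret the faces of a web as moduli, give examples, and close with conjectures and a comparison with other bases.

## 1. Plücker rings and webs

Let $V=\mathbb C^3$, with basis $\varepsilon_1,\varepsilon_2,\varepsilon_3$ and volume form $\langle\cdot,\cdot,\cdot\rangle$. The Plücker ring $R=\mathbb C[V^n]^{\mathrm{SL}(V)}$ is the direct sum of the spaces $R^d$ of invariants of degree $N=3d$ in vectors $v_1,\dots,v_n$. The group $\mathrm{GL}_n$ acts on $R^d$, with Chevalley generators $e_i=v_i\cdot\partial/\partial v_{i+1}$ and $f_i=v_{i+1}\cdot\partial/\partial v_i$. On multilinear polynomials $f_ie_i=1+s_i$, where $s_i$ exchanges $v_i$ and $v_{i+1}$.

A *web* is a planar bipartite graph $D$ in a disk, with $n$ black boundary vertices and trivalent internal vertices. Contracting volume tensors along $D$ gives an invariant $[D]\in R$. A web is *non-elliptic* if it has no vertexless loops, no double edges, and no $4$-cycles of internal vertices. The invariants of non-elliptic webs are called *web invariants*, and they form a basis of $R$ [19, 5].

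Call a web *multilinear* if its boundary vertices have degree one. Splitting the boundary vertices of a non-elliptic web $D$ produces a multilinear one. The invariant $[D]$ is recovered from it by *restitution*, that is, by equating the arguments within consecutive blocks.

A *lattice word* contains each of the letters $1,2,3$ exactly $d$ times, with $\#1\ge\#2\ge\#3$ in every prefix. The growth algorithm [18, §5] is a bijection $u\mapsto D_u$ from lattice words to multilinear non-elliptic webs. It starts with parallel strands labeled by the letters of $u$ and applies local rules, in any order. We need three of them:

- adjacent strands $a,b$ with $a<b$ merge in a *fork*, whose stem is labeled $\{a,b\}$;
- adjacent strands $\{1,2\},3$ are joined;
- adjacent strands $a,\{b,3\}$ with $2\ge a\ge b$ are connected by a rung and continue as $\{a,3\},b$.

Suppose that the first $3$ in $u$ occupies position $i+1$, and put $a=u_{i-1}$, $b=u_i$. One of two cases occurs.

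**(T)** $ab=12$. Let $u^-$ be the lattice word obtained by deleting positions $i-1,i,i+1$.

**(H)** $ab\in\{11,21,22\}$. Let $u'=s_iu$ be the lattice word obtained by replacing $ab3$ by $a3b$.

All our inductions are on $d$, and then on $i$.

**Lemma 1.** *The signs in $W_u=\pm[D_u]$ can be chosen so that $W_\varnothing=1$ and*
$$W_u=\langle v_{i-1},v_i,v_{i+1}\rangle\,W_{u^-}\ \text{ in case (T)},\qquad W_u=(s_i-1)W_{u'}\ \text{ in case (H)}.\tag{1}$$
*Here $W_{u^-}$ is evaluated on the remaining vectors.*

*Proof.* In case (T), the first two rules split off a tripod. In case (H), apply the first and third rules to $ab3$, and the first rule to $a3b$. Both leave the labels $\{a,3\},b$. Hence $D_u$ is obtained from $D_{u'}$ by merging legs $i$ and $i+1$ at a black vertex and splitting them again at a white one. This pair of vertices contracts to $\pm(s_i-1)$. ∎

We use these signs throughout, and fix the signs of all other web invariants by restitution.

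## 2. The dual semicanonical basis

A module $M$ over the preprojective algebra of type $A_{n-1}$ consists of spaces $M_1,\dots,M_{n-1}$ and maps $\iota:M_j\to M_{j+1}$, $x:M_{j+1}\to M_j$ satisfying $\iota x=x\iota$, where $M_0=M_n=0$. Let $\mathcal U\subset \mathrm{GL}_n$ be the upper unitriangular group. There is a function $\varphi_M\in\mathbb C[\mathcal U]$ with
$$\varphi_M\bigl(\exp(t_1e_{i_1})\cdots\exp(t_re_{i_r})\bigr)=\sum_{c}\chi(X_c)\,\frac{t_1^{c_1}\cdots t_r^{c_r}}{c_1!\cdots c_r!}.$$
Here $X_c$ is the variety of composition series of $M$ whose factors, read from the top, are $c_1$ copies of the simple module at $i_1$, then $c_2$ copies of the one at $i_2$, and so on. We use the following facts [22, 10, 11].

- The generic values of $\varphi_M$ on the irreducible components of the module varieties form a basis of $\mathbb C[\mathcal U]$, the *dual semicanonical basis*. (Reading from the bottom replaces $M$ by its dual and gives the same basis.)
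- One has $\varphi_{M\oplus M'}=\varphi_M\varphi_{M'}$.
- The dimension of $\operatorname{Ext}^1(M,M)$ is twice the codimension of the orbit of $M$.

Evaluation on the first three rows of a matrix embeds each $R^d$ in $\mathbb C[\mathcal U]$. The dual semicanonical basis of $R^d$ consists of the basis vectors lying in the image.

## 3. Invariants associated with flags

Let $E=(\mathbb C[x]/x^3)^d$ and $K_j=\ker x^j$. A flag $0=F_0\subseteq\dots\subseteq F_n=E$ is *stable* if $xF_j\subseteq F_{j-1}$ for all $j$. Its *weight* is the sequence $m_j=\dim F_j/F_{j-1}$. Stability implies $x^{n-j}E\subseteq F_j\subseteq K_j$, so
$$M_F=\bigoplus_j K_j/F_j$$
is a module over the preprojective algebra.

**Lemma 2.** *Let $F$ be generic in a component of the variety of stable flags of a given weight. Then $M_F$ is generic in a component of the module variety. The orbit of $M_F$ and the $\operatorname{Aut}(E)$-orbit of $F$ have the same codimension.*

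*Proof.* We may assume $n\ge4$. The module $\bigoplus_jK_j/x^{n-j}E$ is the sum of $d$ copies of the projective at vertex $3$, and stable flags correspond to its quotients. Consider the pairs consisting of a module $M$ and a surjection onto $M$ from this projective module. They form a principal $\prod_j\mathrm{GL}(M_j)$-bundle over the variety of flags, and an open subset of a vector bundle over the module variety. Two surjections onto $M$ differ by an automorphism of the projective module, and all such automorphisms come from $\operatorname{Aut}(E)$. ∎

If $F$ is a complete stable flag with $xF_{j+1}\subseteq F_{j-1}$, then all flags that agree with $F$ away from step $j$ are stable. They form a projective line, the *$j$-line* through $F$.

**Proposition 3.** *The function $\varphi_{M_F}$ is the restriction of an invariant $\varphi_F\in R^d$. These invariants have the following properties.*

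(a) *Repeating a step of $F$ only renumbers the arguments of $\varphi_F$. If $\bar F$ is obtained by omitting steps of $F$, then the corresponding restitution of $\varphi_F$ is $\varphi_{\bar F}$ when $\bar F$ is stable, and $0$ otherwise.*

(b) *One has $\varphi_{F\oplus F'}=\varphi_F\varphi_{F'}$. If $d=1$ and $F$ jumps at $j<k<l$, then $\varphi_F=\langle v_j,v_k,v_l\rangle$.*

(c) *If $F$ is complete and lies on a $j$-line $L$, then $(1+s_j)\varphi_F=\int_L\varphi_{F'}\,d\chi(F')$. If $F$ is complete and lies on no $j$-line, then $(1+s_j)\varphi_F=0$.*

*Proof.* We use Nakajima's operators on constructible functions [23]. Let $e_j\delta_F$ be the indicator function of the stable flags obtained by enlarging $F_j$ by one dimension. Define $f_j\delta_F$ by shrinking $F_j$ instead. Extend both operators by integration against the Euler characteristic.

Sums and intersections of stable flags are stable. Hence $[e_j,f_k]\delta_F$ is supported at $F$, and vanishes for $j\ne k$. For $j=k$ its value is $(m_j-r)-(m_{j+1}-r)=m_j-m_{j+1}$, where $r$ is the rank of $x$ on $F_{j+1}/F_{j-1}$. Only finitely many weights occur, so the Serre relations follow and the action integrates to $\mathrm{GL}_n$.

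Evaluation at the flag $K$ has weight $(d,d,d,0,\dots,0)$ and kills the image of every $f_j$. By the Borel–Weil theorem, sending a function $\gamma$ to $g\mapsto(g\gamma)(K)$ defines an equivariant map to $R^d$. Let $\varphi_F$ be the image of $\delta_F$. Chains of stable flags from $K$ down to $F$ are composition series of $M_F$, so $\varphi_F$ restricts to $\varphi_{M_F}$.

In weight $m$, the substitution $v_{j+1}:=v_j$ is the operator $e_j^{m_{j+1}}/m_{j+1}!$. On $\delta_F$ it replaces $F_j$ by $F_{j+1}$ if the result is stable, and gives $0$ otherwise. Repeating the last step $E$ does not change $M_F$. These two observations prove (a). Part (b) follows from Section 2 and (a). Part (c) is the identity $f_je_j=1+s_j$. ∎

## 4. Conormal varieties

Now fix a flag $K_1\subset K_2\subset K_3=\mathbb C^N$ with $\dim K_c=cd$, and let $x$ vary. Let $P$ be the stabilizer of $K$ and let $\mathcal B$ be the variety of complete flags. Then
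$$T^*\mathcal B=\{(F,x):xF_j\subseteq F_{j-1}\text{ for all }j\}.$$

The $P$-orbits $Y_u\subset\mathcal B$ are indexed by the rearrangements $u$ of $1^d2^d3^d$. A flag $F$ lies in $Y_u$ if there is a basis whose first $j$ vectors span $F_j$ and whose vectors with $u_j\le c$ span $K_c$. In such a basis, the conormal bundle $\Lambda_u$ of $Y_u$ is given by
$$x_{jk}=0\quad\text{unless } j<k \text{ and } u_j<u_k.\tag{2}$$
The union $\Lambda=\bigcup_u\Lambda_u$ is a closed Lagrangian subvariety.

Call $(F,x)\in\Lambda$ *free* if $x^2$ has rank $d$. Then $K_c=\ker x^c$, and Section 3 provides a multilinear invariant $\varphi_{(F,x)}$, which is constant on $P$-orbits. If $u$ is a lattice word, free points are dense in $\Lambda_u$. Indeed, one is obtained by letting $x$ send the $k$th $3$ to the $k$th $2$, and the $k$th $2$ to the $k$th $1$. We write $\rho_u$ for the generic value of $\varphi$ on $\Lambda_u$.

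The free operators $x$ form one $P$-orbit, with connected stabilizer. So for fixed free $x$, the flags $F$ with $(F,x)\in\Lambda_u$ are dense in a component of the Springer fiber of $x$. By Lemma 2, $\rho_u$ is a dual semicanonical basis vector.

We attach a second multilinear form to $u$. Expand indicator functions in local Euler obstructions:
$$\mathbf 1_{Y_w}=\sum_u\eta(u,w)\,\mathrm{Eu}_{\overline Y_u}.\tag{3}$$
Equivalently, $(-1)^{\dim Y_u}\eta(u,w)$ is the multiplicity of $\overline\Lambda_u$ in the characteristic cycle of the sheaf $\mathbb C_{Y_w}$. Put $\varepsilon_w=(\varepsilon_{w_1},\dots,\varepsilon_{w_N})$. Define $\eta_u$ by $\eta_u(\varepsilon_w)=\eta(u,w)$, with value $0$ if $w$ is not a rearrangement of $u$.

## 5. Vanishing cycles

Let $\mathcal F$ be a constructible complex, and let $h$ be a holomorphic function vanishing at a point $o$. Let $T$ be the monodromy of the nearby cycles $\psi_h\mathcal F$. For $k\in\{0,1\}$, put
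$$\nu_k(\mathcal F,h,o)=\chi(\mathcal F_o)-\operatorname{Tr}\bigl(T^k,(\psi_h\mathcal F)_o\bigr).$$
All traces are alternating sums. Thus $-\nu_k$ is the trace of $T^k$ on the vanishing cycles $\operatorname{van}_h\mathcal F=\operatorname{cone}(\mathcal F|_{h=0}\to\psi_h\mathcal F)$. For a proper map $\pi$, base change gives
$$\nu_k(R\pi_*\mathcal F,h,o)=\int_{\pi^{-1}(o)}\nu_k(\mathcal F,h\pi,\cdot)\,d\chi.\tag{4}$$

The numbers $\eta(u,w)$ are normal Morse indices [25, Ch. 5]. That is,
$$\eta(u,w)=\nu_0(\mathbb C_{Y_w}|_U,h,F),\tag{5}$$
where $(F,x)$ is generic in $\Lambda_u$, $U$ is a normal slice to $Y_u$ at $F$, and $dh_F=x|_U$.

A theorem of A'Campo [1] gives a parallel description of $\varphi$. It states that on a manifold, $\nu_1(\mathbb C,h,o)$ equals $1$ if $dh_o=0$, and $0$ otherwise.

**Lemma 4.** *The dual of the space of multilinear invariants is spanned by functionals $\lambda$ with the following property. There is a $P$-equivariant complex $\mathcal F_\lambda$ on $\mathcal B$ such that*
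$$\lambda(\varphi_{(F,x)})=\nu_1(\mathcal F_\lambda|_U,h,F)$$
*whenever $(F,x)$ is free, $U\ni F$ is a submanifold transversal to the orbits, and $dh_F=x|_U$.*

*Proof.* The functionals $\lambda(\varphi)=\bigl((1+s_{j_1})\cdots(1+s_{j_r})\varphi\bigr)(\varepsilon_{1^d2^d3^d})$ span. Let $X$ be the smooth projective variety of sequences $(F^0,\dots,F^r)$ in which $F^0$ refines $K$ and $F^l$ agrees with $F^{l-1}$ away from step $j_l$. Let $\pi:X\to\mathcal B$ record $F^r$.

By Proposition 3(a,c), $\lambda(\varphi_{(F,x)})$ is the Euler characteristic of the set of points of $\pi^{-1}(F)$ at which every step runs along a $j_l$-line for $x$. The image of $d\pi$ is spanned by the Lie algebra of $P$ and those of the minimal parabolic subgroups attached to the steps. So this set is exactly the locus in $\pi^{-1}(F)$ where $\pi^*x=0$.

By equivariance, $\pi^{-1}(U)$ is smooth, and that locus consists of the critical points of $h\pi$ over $F$. Take $\mathcal F_\lambda=R\pi_*\mathbb C$, and apply (4) and A'Campo's theorem. ∎

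The next proposition is in the spirit of the formulas of Iomdin, Lê and Siersma [26] for one-dimensional critical loci.

**Proposition 5.** *Let $L$ be a smooth curve through a point $o$ of a complex manifold $U$. Let $\mathcal F$ be constructible for a Whitney stratification in which $\{o\}$ and $L\setminus\{o\}$ are strata. Let $h$ vanish on $L$, with $dh_o\ne0$. Assume that:*

- *near $dh_o$, the union of the conormal bundles of the strata equals $T^*_oU\cup T^*_LU$;*
- *the cohomology sheaves of $\operatorname{van}_h\mathcal F$ on $L\setminus\{o\}$ have trivial monodromy around $o$.*

*Let $z$ be a generic linear function in local coordinates centered at $o$. Then for small $\epsilon\ne0$ and for $o'\in L\setminus\{o\}$ close to $o$,*
$$\nu_k(\mathcal F,h,o)=\nu_k(\mathcal F,h+\epsilon z,o)+\nu_k(\mathcal F,h,o').$$

*Proof.* We first reduce to the plane. Near $o$, the hypersurface $h=0$ is transversal to all strata outside $L$. By Bertini's theorem, $g=(h,z)$ is therefore a stratified submersion along $g^{-1}(0)\setminus\{o\}$. Choose a small closed ball $B$ around $o$. Over a much smaller polydisk, $g$ is also a stratified submersion on $\partial B$, and it is finite on its critical set. Hence $\mathcal G=Rg_*(\mathcal F|_B)$ is constructible there [17, §§5.4, 8.5]. Its cohomology sheaves are locally constant off the discriminant curve $\Gamma$, and on $\Gamma\setminus\{0\}$.

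The only branch of $\Gamma$ tangent to the axis $h=0$ is the axis $g(L)$ itself. Indeed, such a branch is the image of points tending to $o$ at which a covector close to $dh$ is conormal to a stratum. By the first assumption, these points lie on $L$.

Each of the three functions in the statement has at most one stratified critical point in the relevant fiber of $g$, namely $o$ or $o'$. By proper base change we may replace $\mathcal F$ by $\mathcal G$.

Now blow up the origin of the plane, with exceptional curve $C$. For $c\in C$, let $t(c)$ be the trace of $T^k$ on the nearby cycles at $c$ of the pulled-back complex, taken for a local equation of $C$. It does not depend on the equation.

Let $l=h+\epsilon z$, where now $\epsilon$ may be zero, and let $c_\epsilon\in C$ be the direction of $\ker l$. Away from $c_\epsilon$, the function $l$ is an equation of $C$. At $c_\epsilon$ it is a product of two local coordinates, and the cohomology sheaves are locally constant where this product is nonzero. The Milnor fiber there retracts to a circle, and $T$ acts through automorphisms of the coefficient systems. So the local trace at $c_\epsilon$ is zero, and
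$$\operatorname{Tr}\bigl(T^k,(\psi_l\mathcal G)_0\bigr)=\int_Ct\,d\chi-t(c_\epsilon).$$
It follows that $\nu_k(\mathcal G,h,0)-\nu_k(\mathcal G,h+\epsilon z,0)=t(c_0)-t(c_\epsilon)$.

Use the chart $(h/z,z)$, and let $\gamma$ be the loop on which $z$ circles $0$ while $h/z$ stays constant. Then $t(c_0)$ and $t(c_\epsilon)$ are the traces of $\gamma^k$ on the stalks of $\mathcal G$ on the axis $h=0$ and just off it. Thus $t(c_0)-t(c_\epsilon)$ is minus the trace of $\gamma^k$ on $\operatorname{van}_h\mathcal G$ at a point of the punctured axis.

The loop $\gamma$ winds once around $h=0$ and once around $z=0$. The second monodromy is trivial by assumption, so $\gamma$ acts as $T$. The difference is therefore $\nu_k(\mathcal G,h,g(o'))$. ∎

## 6. Adjacent components

In this section $u$ is a lattice word in case (H). Let $H_j\subset T^*\mathcal B$ be the hypersurface $xF_{j+1}\subseteq F_{j-1}$. Its characteristic curves are the $j$-lines, along which $x$ is constant. By (2), we have $\Lambda_u\subset H_{i-1}$ and $\Lambda_{u'}\subset H_i$, and
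$$Z=\Lambda_u\cap H_i$$
is a smooth irreducible divisor in $\Lambda_u$.

Through each $o=(F,x)\in Z$ pass an $i$-line $L$ and an $(i-1)$-line $L'$. The affine lines $L\setminus\{o\}$ fiber $\Lambda_{u'}$. In particular, a generic point of $Z$ is free. By (2), it also satisfies $x_{i-1,i+1}\neq0$. This makes $L$ transversal to $H_{i-1}$ and $L'$ transversal to $H_i$. Hence the lines $L'$ sweep out a dense subset of $\overline\Lambda_u$.

**Lemma 6.** *For generic $o\in Z$ there is a nilpotent $\theta\in\operatorname{Lie}P$ such that $\exp(\mathbb C\theta)$ fixes $L'$ pointwise and acts on $L\setminus\{o\}$ by all translations.*

*Proof.* Since the first $3$ is in position $i+1$, we have $F_i\subset K_2$. Choose $\alpha\in F_{i+1}\setminus K_2$ and $\beta\in(F_i\cap K_b)\setminus F_{i-1}$. Then $x\beta\in F_{i-2}$ and $x\alpha\in F_{i-1}\setminus F_{i-2}$.

If $b=1$, take a linear functional $\mu$ with $\mu(K_2)=0$ and $\mu(\alpha)=1$. Put $\theta(v)=\mu(v)\beta$.

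If $b=2$, then $a=2$, so $x\alpha\notin F_{i-2}+K_1$. Take $\mu$ with $\mu(F_{i-2}+K_1)=0$ and $\mu(x\alpha)=1$. Put $\theta(v)=\mu(xv)\beta+\mu(v)x\beta$.

In both cases $\theta$ commutes with $x$, hence preserves $K$, and
$$\theta F_{i-2}=0,\qquad\theta F_i\subseteq F_{i-2},\qquad\operatorname{im}\theta\subseteq F_i,\qquad\theta\alpha\equiv\beta \pmod{F_{i-2}}.$$
The lemma follows. ∎

**Proposition 7.** *For generic $o\in Z$, the only components of $\Lambda$ that meet $L$ are $\overline\Lambda_u$ and $\overline\Lambda_{u'}$.*

*Proof.* By Lemma 6, every point of $L$ can be moved arbitrarily close to $o$ by $P$. So it suffices to show that no third component contains $Z$.

Let $\tau$ be a local equation of $H_i$ at $o$. Its Hamiltonian flow is transversal to $H_{i-1}$. Let $\sigma$ be the time along this flow, measured from $H_{i-1}$. Complete $\sigma,\tau$ to Darboux coordinates $(y,p,\sigma,\tau)$. Since $Z$ is Lagrangian in $\{\sigma=\tau=0\}$, we may arrange that $Z=\{p=\sigma=\tau=0\}$. The $i$-lines are the $\sigma$-lines in $\{\tau=0\}$, and the $(i-1)$-lines are the $\tau$-lines in $\{\sigma=0\}$. Hence locally
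$$\overline\Lambda_u=\{p=\sigma=0\},\qquad\overline\Lambda_{u'}=\{p=\tau=0\}.$$

Fix a generic point $y_0$ of $Z$, and take its element $\theta$ from Lemma 6. The action of $\theta$ has Hamiltonian $Q=\operatorname{tr}(\theta x)$, which vanishes on $\Lambda$. Since $Q$ is constant on both families of lines,
$$Q=Q_0(y,p)+\sigma\tau\,Q_1(y,p,\sigma,\tau).$$
The chosen point is fixed, so $Q_0(y_0,p)=O(|p|^2)$. The vector field vanishes on $L'$ and has a zero of order exactly two on $L$. So $Q_1(y_0,0,\sigma,\tau)$ is $\sigma$ times a unit. Therefore
$$Q(y_0,p,\sigma,\tau)=\sigma^2\tau\cdot(\text{unit})+O(|p\,\sigma\tau|)+O(|p|^2).\tag{6}$$

Suppose that a third component contains $Z$. Its normalization has a divisor dominating $Z$. Near a generic point of that divisor there are coordinates $(y,\zeta)$ in which the divisor is $\zeta=0$. The symplectic form vanishes on the component, so
$$\pm\,\partial_\zeta p_j=\partial_\zeta\sigma\,\partial_{y_j}\tau-\partial_{y_j}\sigma\,\partial_\zeta\tau.$$

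If $\sigma$ or $\tau$ vanished identically, so would $p$, and the component would be $\overline\Lambda_u$ or $\overline\Lambda_{u'}$. So $\sigma$ and $\tau$ have finite orders $A,B\ge1$ in $\zeta$. By the last identity, $p$ has order at least $A+B$. Along a generic curve $y=y_0$, the first term of (6) then has order exactly $2A+B$, and the other terms have order at least $2A+2B$. This contradicts the vanishing of $Q$ on $\Lambda$. ∎

## 7. Main results

**Theorem 8.** *For all $n$ and $d$, the web basis of $R^d$ coincides with the dual semicanonical basis.*

Definition (3) makes sense for any dimensions of $K_1\subseteq K_2\subseteq K_3$. The $P$-orbit closures in $\mathcal B$ and the Schubert varieties in the two-step flag variety $\mathrm{GL}(K_3)/P$ have the same preimages in the group, up to inversion. So $\eta$ is the inverse of the matrix of local Euler obstructions of these Schubert varieties.

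Every word $u$ in the letters $1,2,3$ extends to a lattice word $\alpha u\beta$. For example, if $u$ has length $m$, take $\alpha=1^{2m}2^m$ and $\beta$ of the form $2\cdots23\cdots3$.

**Theorem 9.** *Let $u$ be any word in the letters $1,2,3$, let $w$ be a rearrangement of $u$, and let $\alpha u\beta$ be a lattice word. Then*
$$\eta(u,w)=W_{\alpha u\beta}(\varepsilon_{\alpha w\beta}).$$

The right side is a signed count of proper $3$-colorings of the edges of a web, with prescribed colors at the boundary. Both theorems rest on the following statement.

**Proposition 10.** *For every lattice word $u$, we have $\rho_u=\eta_u=W_u$.*

*Proof.* We show that $\rho$ and $\eta$ satisfy the recursion (1).

*Case (T).* Let $(F,x)\in\Lambda_u$ be generic. By (2), the $\mathbb C[x]/x^3$-module $F_{i+1}/F_{i-2}$ is free of rank one. So $F_{i+1}=F_{i-2}\oplus E''$ with $E''$ free. Since $E''$ is injective, the projection $F_{i+1}\to E''$ extends to all of $E$. Its kernel $E'$ gives a decomposition
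$$(F,x)=(F',x')\oplus(F'',x''),$$
where $(F',x')\in\Lambda_{u^-}$ and $F''$ jumps at $i-1,i,i+1$. Conversely, all such direct sums lie in $\Lambda_u$. Their $P$-translates are thus dense, and we may take $(F,x)$ and $(F',x')$ generic simultaneously. Proposition 3(b) now gives the recursion for $\rho$.

For $\eta$, let the circle act by scalars on $E''$ and trivially on $E'$. It lies in $P$ and fixes $(F,x)$. In (5), choose the slice, the function, and the Milnor ball to be invariant. Euler characteristics can then be computed on the fixed locus, which near $F$ is the product of the flag varieties of $E'$ and $E''$.

Let $w''=w_{i-1}w_iw_{i+1}$, and let $w^-$ be the rest of $w$. The orbit $Y_w$ meets this product in $Y_{w^-}\times Y_{w''}$ if $w''$ is a permutation of $123$, and misses it otherwise. Euler obstructions are multiplicative, so in the first case $\eta(u,w)=\eta(u^-,w^-)\,\eta(123,w'')$, and in the second $\eta(u,w)=0$. All Schubert varieties for $\mathrm{GL}_3$ are smooth. Hence $\eta(123,w'')$ is the Möbius function of the Bruhat order, which is $\operatorname{sign}(w'')$. This is the recursion for $\eta$.

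*Case (H).* We treat the two forms together. Take either $k=1$ and $\mathcal F=\mathcal F_\lambda$, or $k=0$ and $\mathcal F=\mathbb C_{Y_w}$. Let $c_u$ denote $\lambda(\rho_u)$ or $\eta(u,w)$ respectively, and define $c_{u'}$ in the same way.

Let $o=(F,x)\in Z$ be generic, and identify its $i$-line $L$ with a line in $\mathcal B$. Let $q$ be the projection of $\mathcal B$ that forgets step $i$. The covector $x$ is pulled back from a generic conormal vector $\bar x$ of the orbit $q(Y_u)$. Choose a normal slice $S$ to this orbit at $q(F)$, and a function $\bar h$ on $S$ that vanishes at $q(F)$ with differential $\bar x|_S$. Put
$$U=q^{-1}(S),\qquad h=\bar h\circ q.$$
Then $U$ is transversal to all orbits, $U\cap Y_u=\{F\}$, and $U\cap Y_{u'}=L\setminus\{F\}$. Along $L$ we have $h=0$ and $dh=x|_U$. Restriction of covectors identifies $\Lambda|_U$ with the union of the conormal bundles of the strata of $U$. So Proposition 7 gives the first hypothesis of Proposition 5.

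Let $F'\in L\setminus\{F\}$. By Proposition 7, the microsupport of $\mathcal F|_U$ lies in $T^*_LU$ near $dh_{F'}$. By [17, Proposition 6.6.1], the complex is microlocally isomorphic there to a constant complex on $L$. Hence $\operatorname{van}_h(\mathcal F|_U)$ is locally constant on $L\setminus\{F\}\cong\mathbb C$, and its monodromy is trivial. This is the second hypothesis.

Moreover, $\nu_k(\mathcal F|_U,h,F')=c_{u'}$. For $k=0$, both sides are the Euler characteristic of that constant complex. For $k=1$, this follows from Lemmas 4 and 6.

The differential of $h+\epsilon z$ at $F$ corresponds to a point of $\Lambda_u\setminus Z$ close to $o$. Since $o$ is generic in the divisor $Z$, that point is generic in $\Lambda_u$. So $\nu_k(\mathcal F|_U,h+\epsilon z,F)=c_u$. Proposition 5 now gives $\nu_k(\mathcal F|_U,h,F)=c_u+c_{u'}$, and therefore
$$\int_L\nu_k(\mathcal F|_U,h,\cdot)\,d\chi=c_u+2c_{u'}.\tag{7}$$

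For $k=1$, the left side of (7) is $\lambda\bigl((1+s_i)\rho_{u'}\bigr)$, by Lemma 4 and Proposition 3(c). For $k=0$, by (4) and (5), it is the coefficient of $\mathrm{Eu}_{\overline{q(Y_u)}}$ in $q_*\mathbf 1_{Y_w}$. This equals the coefficient of $\mathrm{Eu}_{\overline Y_{u'}}$ in
$$q^*q_*\mathbf 1_{Y_w}=\mathbf 1_{Y_w}+\mathbf 1_{Y_{s_iw}},$$
namely $\bigl((1+s_i)\eta_{u'}\bigr)(\varepsilon_w)$. Thus $\rho_u=(s_i-1)\rho_{u'}$ and $\eta_u=(s_i-1)\eta_{u'}$. ∎

*Proof of Theorem 8.* A web invariant $[D]$ is a restitution of some $W_u$. By Proposition 10, $W_u=\varphi_F$ for $F$ generic in a component of the Springer fiber. Since $[D]\ne0$, Proposition 3(a) shows that the corresponding coarser flag $\bar F$ is stable and that $[D]=\varphi_{\bar F}$.

The complete flags refining stable flags of this weight form a closed subvariety of the Springer fiber. It is a bundle with irreducible fibers, and our component is one of its components. So $\bar F$ is generic in a component of the base. By Lemma 2, $[D]$ belongs to the dual semicanonical basis. Since web invariants span $R^d$, no other dual semicanonical basis vector lies in $R^d$. ∎

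*Proof of Theorem 9.* Forget the steps of a flag that lie strictly inside the block of positions occupied by $u$. This maps $Y_{\alpha u\beta}$ and $Y_{\alpha w\beta}$ onto the same orbit. Over that orbit the projection is a locally trivial stratified fibration. Its fiber is the smaller flag variety, with strata indexed by the rearrangements of $u$. Euler obstructions are local and are unaffected by smooth factors. Hence $\eta(u,w)=\eta(\alpha u\beta,\alpha w\beta)$, and Proposition 10 applies. ∎

## 8. Faces and moduli

**Theorem 11.** *Let $D$ be a non-elliptic web with $g$ internal faces, whose boundary vertices have degree at most one. Let $M$ be generic in the component corresponding to $[D]$. Then $\dim\operatorname{Ext}^1(M,M)=2g$.*

*Proof.* Discard isolated boundary vertices, so that $D=D_u$. Let $\operatorname{mod}(\cdot)$ denote the codimension of a generic $P$-orbit. By Lemma 2, we must show that $\operatorname{mod}(\Lambda_u)=g$.

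The stabilizer of a free point is the unit group of its endomorphism algebra. It acts on each $F_j/F_{j-1}$ by a character. These characters come from algebra homomorphisms, so the distinct ones are independent. Call two positions *linked* if their characters agree. We show at the same time that, at a generic point of $\Lambda_u$, two positions are linked exactly when they lie in the same connected component of $D_u$.

In case (T), both claims follow from the decomposition in the proof of Proposition 10 and the Krull–Schmidt theorem.

In case (H), Lemma 6 gives $\operatorname{mod}(Z)=\operatorname{mod}(\Lambda_{u'})$. It also shows that the stabilizer $G_o$ of a generic $o\in Z$ is generated by $\exp(\mathbb C\theta)$ and the stabilizer of another point of $L$. So the links at $o$ are those for $u'$, with positions $i$ and $i+1$ exchanged.

We claim that $G_o$ induces no nontrivial translation of $L'\setminus\{o\}$. Otherwise $\varphi$ would be constant there, as it is on $L\setminus\{o\}$. Proposition 3(c) would then give $s_{i-1}W_u=\varphi_o=s_iW_{u'}$. Together with (1) and $s_{i-1}W_{u'}=-W_{u'}$, this says that the antisymmetrization of $W_{u'}$ in positions $i-1,i,i+1$ vanishes.

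That antisymmetrization is a nonzero multiple of $\langle v_{i-1},v_i,v_{i+1}\rangle[D']$. Here $D'$ is the planar web obtained from $D_{u'}$ by removing the fork at $i-1,i$ and joining its stem to leg $i+1$. But $[D']\ne0$, because Kuperberg's reduction rules have positive coefficients under a suitable sign convention [18, §3]. This proves the claim.

So $G_o$ acts on $L'\setminus\{o\}$ by homotheties, through the ratio of the characters at positions $i-1$ and $i$. There are two possibilities.

- Legs $i-1$ and $i+1$ of $D_{u'}$ lie in one component. The action is then trivial. So $\operatorname{mod}(\Lambda_u)=\operatorname{mod}(Z)+1$, and the links are unchanged. Correspondingly, $D_u$ has one more internal face than $D_{u'}$.
- They lie in different components. The action then has a dense orbit. So $\operatorname{mod}(\Lambda_u)=\operatorname{mod}(Z)$, and the two classes of linked positions merge. Correspondingly, two components merge in $D_u$ and no face is created. ∎

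Cluster monomials of $R$ are dual semicanonical basis vectors attached to rigid modules [12]. Cluster and coefficient variables are irreducible [14], and the invariant of a planar tree is such a variable [5], [6, §8]. Combining these facts with Theorems 8 and 11 gives the following.

**Corollary 12.** *Every cluster monomial in $R$ is a web invariant. If it has degree at most one in each vector, then its web is a forest. The cluster and coefficient variables of degree at most one in each vector are exactly the invariants of planar trees.*

These statements are among those predicted in [5, 6]. Fraser [8] proved the first for $n\le9$.

## 9. Examples

Take $u=112233$, and abbreviate $\langle v_j,v_k,v_l\rangle$ to $\langle jkl\rangle$. Then $u'=112323$ and $W_{u'}=\langle156\rangle\langle234\rangle$. A generic point $o\in Z$ is a direct sum of two flags with $d=1$, and $\varphi_o=\langle146\rangle\langle235\rangle$. The identity $\varphi_o=\rho_{u'}+\rho_u$ from Section 7 becomes
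$$\langle146\rangle\langle235\rangle=\langle156\rangle\langle234\rangle+W_u.$$
So $W_u$ is one of the two quadratic cluster variables for $n=6$.

For $u=111222333$, the web is a hexagon that carries legs and forks alternately. Its component is a one-parameter family of modules, and $W_u$ is not a cluster monomial.

It is conjectured in [6, §10] that a web invariant is a cluster monomial exactly when it is given by a forest diagram, in which crossings and repeated leaves are allowed. The hexagon shows that the "if" part fails for decomposable invariants. Let $n=10$. Name the vectors $y,p_1,a_1,b_1,p_2,a_2,b_2,p_3,a_3,b_3$ in order, and put $\ell_j=a_j\times b_j$. The operator
$$A(v)=\ell_3\times(p_3\times(\ell_2\times(p_2\times(\ell_1\times(p_1\times v)))))$$
kills $p_1$, and its trace is a hexagon invariant. The Cayley–Hamilton theorem on $V/\mathbb Cp_1$ gives
$$\langle p_1,y,A^2y\rangle=\operatorname{tr}(A)\,\langle p_1,y,Ay\rangle.\tag{8}$$
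The left side is a tree diagram. It is not a cluster monomial, since $R$ is factorial and $\operatorname{tr}(A)$ is not a scalar multiple of one.

Nevertheless, (8) is a web invariant up to sign. Draw $\langle p_1,y,Ay\rangle$ as a path that runs around the hexagon and joins two copies of the fork $y\times p_1$. Remove the crossings as follows.

- At each $c\in\{\ell_1,p_2,\ell_2,p_3,\ell_3\}$, use $\langle c,\alpha,\beta\rangle c=(c\times\alpha)\times(c\times\beta)$. This replaces a vertex of the path by a chain of three, with the middle one joined to the hexagon.
- The leg from the hexagon to $p_1$ crosses the stem of $y\times p_1$. These two pair to zero, so the crossing can be replaced by a rung.
- Two copies of the same fork cross once. Since $v\times v=0$, the crossing can be replaced by the pair of vertices in Lemma 1.

The internal faces of the resulting web are nine hexagons and one octagon, so it is non-elliptic.

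## 10. Conjectures

Our results concern webs in a disk. There the dual semicanonical basis agrees with the generic basis of the cluster algebra [13]. For $\mathrm{SL}_2$, the generic basis of an unpunctured marked surface consists of multicurves [15]. This suggests the first statement below, and Theorem 11 suggests the second. Neither is proved here.

**Conjecture 13.** *For a marked bordered surface, the bi-web invariants of [6, §12] form the generic basis of the $\mathrm{SL}_3$ Fock–Goncharov cluster algebra, up to signs and Laurent monomials in the coefficients.*

**Conjecture 14.** *Theorem 11 holds for every non-elliptic web, with $g$ replaced by the first Betti number of the unclasping of its arborization [5, §10].*

## 11. Remarks on other bases

The equality $\rho_u=\eta_u$ is an instance of the comparison between semicanonical bases and characteristic cycles proposed by Lusztig [21] and by Geiß, Leclerc and Schröer [10]. Deng and Xu [4] approached that comparison through vanishing cycles and proved it for the quiver $A_2$. Theirs is the earlier work closest in method to Section 5.

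Let $P_{w',w}$ be the local intersection cohomology polynomial of $\overline Y_w$ along $Y_{w'}$. The multiplicity of $\overline\Lambda_u$ in the characteristic cycle of $\mathrm{IC}(\overline Y_w)$ is
$$\Bigl|\sum_{w'}P_{w',w}(1)\,\eta(u,w')\Bigr|,$$
so Theorem 9 computes it in every two-step flag variety. These cycles were known to be irreducible for Grassmannians [3] and for covexillary Schubert varieties [27].

The tensors $\sum_{w'}P_{w',w}(1)\,\varepsilon_{w'}$ form the canonical basis at $q=1$ [9]. For a lattice word $u$, the multiplicities above are therefore, up to sign, the coefficients of $W_u$ in the dual canonical basis. At $q=1$, the failure of webs to be dual canonical [18] is thus measured exactly by the reducibility of characteristic cycles, first observed in type $A$ by Kashiwara and Saito [16].

Fontaine, Kamnitzer and Kuperberg [7] showed that webs also differ from the Satake basis. Lamberti [20] related powers of one-cycle webs to Chebyshev polynomials. By Theorem 8, both results can now be read as statements about the dual semicanonical basis.
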